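\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\En}{\mathcal E}
\newcommand{\LA}{\langle}
\newcommand{\RA}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Long-time existence and curvature growth]{Long-time existence with forcing, and curvature growth, for Yang-Mills flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that four-dimensional Yang-Mills flow cannot concentrate energy in finite time, even when driven by an arbitrary force in $L^2_tH^1_x$. Long-time existence for Yang-Mills-Higgs flow follows. For the unforced flow on a closed manifold, we bound the curvature by an $N$-fold exponential of time, where $N$ is the number of bubbles allowed by the energy.
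\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a Riemannian four-manifold without boundary, carrying a principal bundle with compact structure group $G$. Any smooth path of connections $A(t)$, with curvature $F=F_A$, satisfies an equation
\begin{equation}\tag{YM$_J$}
\frac{\partial A}{\partial t}=-D_A^*F_A+J,
\end{equation}
which defines the \emph{force} $J$. The case $J=0$ is the Yang-Mills flow (YM). Background can be found in \cite{DK}.

Struwe \cite{Struwe} showed that (YM) remains smooth until energy concentrates at a point. Schlatter, Struwe, and Tahvildar-Zadeh \cite{SSTZ} conjectured that this never happens in finite time, and Waldron \cite{W} proved their conjecture. Later work has addressed uniqueness of weak solutions \cite{CH}, convergence under additional hypotheses \cite{DayW}, and bubbling at infinite time \cite{SWZ}.

Two questions remain. The first is whether Waldron's theorem survives a perturbation of the equation. The basic test case is Yang-Mills-Higgs flow. Here Fang and Hong \cite{FH} developed the analogue of Struwe's theory, and long-time existence is recorded as an open problem in \cite{Zhang, SZZ}.

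The second is how fast the curvature can grow. Waldron \cite[\S 6]{W} proves an exponential lower bound for the \emph{outermost} scale of concentration around a fixed point. This does not control the bubbles at smaller scales, and to our knowledge no explicit bound on $\sup_M|F(t)|$ has been available for general solutions.

Our main theorem answers the first question.

\begin{thm}\label{main}
Let $A(t)$ be a smooth solution of \textup{(YM$_J$)} on $M\times[0,T)$, with $T<\infty$ and
\begin{equation}\label{hyp}
\sup_{0\le t<T}\int_M|F(t)|^2\,dV+\int_0^T\!\!\int_M\left(|J|^2+|\nabla_AJ|^2\right)dV\,dt<\infty .
\end{equation}
Then for every $x\in M$,
$$\lim_{\lambda\to0}\ \limsup_{t\to T}\int_{B_\lambda(x)}|F(t)|^2\,dV=0 .$$
\end{thm}

\noindent For $J=0$ this is \cite[Theorem 1.1]{W}; smooth convergence as $t\to T$ then follows from $\epsilon$-regularity. Our proof does not use that theorem. The Sobolev exponent is optimal: there is a path which concentrates in finite time and has $J\in L^\infty_tW^{1,p}_x$, for any given $p<2$ (Proposition \ref{ex1}).

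Now let $V$ be an orthogonal representation of $G$, and let $W:V\to\R$ be a smooth invariant function with $\LA\nabla W(v),v\RA\ge-C(1+|v|^2)$. The usual Higgs potentials are of this kind. For a section $\phi$ of the associated bundle, the gradient flow of $\int\frac12|F|^2+\frac12|\nabla_A\phi|^2+W(\phi)$ is
\begin{equation}\tag{YMH}
\partial_tA=-D_A^*F_A+J_\phi,\qquad \partial_t\phi=-\nabla_A^*\nabla_A\phi-\nabla W(\phi),
\end{equation}
where $\LA J_\phi,a\RA=-\LA\nabla_A\phi,a\cdot\phi\RA$.

\begin{cor}\label{ymh}
If $M$ is closed, then \textup{(YMH)} has a smooth solution on $M\times[0,\infty)$ for all smooth initial data, and every smooth solution extends for all time.
\end{cor}

For the second question, let $\hbar=\hbar(G)>0$ be the infimum of $\int|F|^2$ over non-flat Yang-Mills $G$-connections on $S^4$. Write $\exp_N$ for the $N$-th iterate of the exponential function.

\begin{thm}\label{tower}
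Let $M$ be closed, and let $A(t)$, $t\ge0$, be a smooth solution of \textup{(YM)} with $|F(0)|\le\Lambda$. Suppose that for some $R>0$ and some integer $N\ge1$,
\begin{equation}\label{level}
\int_{B_R(x)}|F(t)|^2\,dV\le\Theta<(N+1)\hbar\qquad(x\in M,\ t\ge0).
\end{equation}
Then
$$\sup_M|F(t)|\le\exp_N\big(C(1+t)\big),$$
where $C$ depends only on $M,G,\Lambda,R,\Theta$, and $N$. In particular, such a bound holds for every solution, with $N=\max\{1,\lfloor\hbar^{-1}\int_M|F(0)|^2\rfloor\}$.
\end{thm}

\noindent For $N=1$ the bound is sharp: Proposition \ref{ex2} gives a solution on $\mathbb{CP}^2$ which satisfies (\ref{level}) and whose curvature grows exponentially. Doubly exponential rates on $\R^4$ are described by Sire, Wei, and Zheng \cite{SWZ}. We do not know whether the heights $N\ge2$ are attained on closed manifolds.

Both theorems follow from one local estimate, Theorem \ref{technical}. The energy identities are collected in \S\ref{s:energy}, and \S\ref{s:idea} outlines the argument and its debt to \cite{W}. The estimates in the neck occupy \S\ref{s:elliptic}--\ref{s:decay}. Theorem \ref{main}, Theorem \ref{tower}, and Corollary \ref{ymh} are proved in \S\ref{s:main}, \S\ref{s:growth}, and \S\ref{s:ymh}, respectively. The two examples are in the Appendix.

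\section{Energy identities}\label{s:energy}

A small constant $\epsilon_0>0$, depending only on $G$, will be fixed in \S\ref{s:elliptic}--\ref{s:decay}. Until then, $c$ and $C$ depend only on $G$, and not on $\epsilon_0$. Constants $C_E$ may also depend on $\epsilon_0$ and on the energy bound $E$ below.

Let $B_1\Subset M$ be a geodesic ball within the injectivity radius of its center, with radial coordinate $r$, and put $s=\log r$. By Gauss's Lemma,
$$\bar g:=r^{-2}g=ds^2+g_s .$$
Let $g_0=ds^2+g_{S^3}$. We call $B_1$ \emph{normalized} if
\begin{equation}\label{normal}
|\bar g-g_0|_{g_0}+|\nabla^{g_0}\bar g|_{g_0}\le\epsilon_0r^2 .
\end{equation}
Any sufficiently small ball $B_R$ becomes normalized under the rescaling $(g,t)\to(R^{-2}g,R^{-2}t)$.

Through Theorem \ref{technical}, $A(t)$ is a smooth path of connections over the closure of a normalized ball. We write
$$U=D^*F,\qquad u(t)^2=\int_{B_1}\left(|U|^2+|J|^2+|\nabla J|^2\right)dV,\qquad\En(\rho,t)=\int_{B_\rho}|F(t)|^2\,dV,$$
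and assume $\En(1,t)\le E$, where $E\ge1$. Rescaling with $R\le1$ does not increase $\int u^2dt$. An integral $\int_{r_1}^{r_2}dV$ is taken over $B_{r_2}\setminus B_{r_1}$. The inequalities of Kato, Sobolev, and Hardy give
\begin{equation}\label{hardy}
\|J\|_{L^4(B_1)}+\|J/r\|_{L^2(B_1)}\le Cu .
\end{equation}

Since $\partial_tF=D(J-U)$, any Lipschitz function $\psi(x,t)$ with compact support in space satisfies
\begin{equation}\label{energy}
\frac12\frac d{dt}\int\psi|F|^2\,dV=\int\left(\tfrac12\partial_t\psi\,|F|^2+\LA J-U,\ \psi U-\iota_{\nabla\psi}F\RA\right)dV .
\end{equation}
If $\psi$ is independent of time, with $0\le\psi\le1$ and $|\nabla\psi|\le C/\ell$, it follows that
\begin{equation}\label{local}
\left|\int\psi\left(|F(t_2)|^2-|F(t_1)|^2\right)dV\right|\le C\int_{t_1}^{t_2}u^2\,dt+\frac{C\sqrt E}{\ell}\int_{t_1}^{t_2}u\,dt .
\end{equation}
When $J=0$, the last term alone bounds the \emph{increase} of $\int\psi|F|^2$.

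The stress-energy tensor $S_{ij}=\LA F_{ik},F_{jk}\RA-\frac14g_{ij}\LA F_{k\ell},F_{k\ell}\RA$ is trace-free, and the Bianchi identity gives $\nabla_iS_{ij}=\LA U_k,F_{kj}\RA$; see \cite[\S 2]{W}. Thus, for smooth $\psi$,
\begin{equation}\label{stress}
\int\LA U,\iota_{\nabla\psi}F\RA\,dV=\int S_{ij}\nabla^i\nabla^j\psi\,dV .
\end{equation}
Fix a smooth nonincreasing function $\varphi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\begin{lemma}\label{moment}
Let $0<\rho(t)\le1/4$ be Lipschitz and nondecreasing, and put
$$I(t)=\int r^2\varphi(r/\rho)|F|^2\,dV.$$
Then
$$-I'\le C\left(I+\int_\rho^{2\rho}|F|^2\,dV+\int_{B_{2\rho}}r^2|U|^2\,dV+\rho^4u^2+u\,\|r^2F\|_{L^2(B_{2\rho})}\right).$$
\end{lemma}

\begin{proof}
Take $\psi=r^2\varphi(r/\rho)$ in (\ref{energy}) and (\ref{stress}). Then $\partial_t\psi\ge0$ and $|\nabla\psi|\le Cr$. By (\ref{normal}), the trace-free part of $\nabla^2\psi$ is bounded by $Cr^2$ on $B_\rho$ and by $C$ on $B_{2\rho}$. The terms containing $J$ are estimated by (\ref{hardy}).
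\end{proof}

\subsection{Idea of the proof}\label{s:idea}
We follow the strategy of Waldron \cite[\S 2.1]{W}. A bubble of size $\lambda$ has $I\sim\lambda^2$. The curvature decays like $r^{-4}$ away from the bubble, and the identity $D^*U=0$ makes $U$ decay like $r^{-3}$. Lemma \ref{moment} then suggests that shrinking the bubble by a fixed factor in a short time costs $c/|\log\lambda|$ of $\int u^2dt$. These costs sum to a harmonic series.

In \cite{W}, the decay comes from pointwise comparison arguments. It takes effect only after a waiting time, which requires an induction on the earlier history of the solution. We depart from this in three ways.

First, we prove decay by weighted $L^2$ estimates, which tolerate a rough force. Second, we let the weights and the cutoff radius $\rho$ grow with time. This removes the waiting time, so the cost can be charged on each interval with no information about the past (Proposition \ref{step}). Third, we measure scale by the radius enclosing a prescribed energy $\kappa$. Lowering $\kappa$ in steps of almost $\hbar$ reaches the innermost bubble, at the price of one exponential per step.

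The sharp decay of Yang-Mills fields goes back to Uhlenbeck \cite{Urem} and R\aa de \cite{Rade}, and the use of weights is in the manner of Agmon \cite{Agmon}. Lemma \ref{leray} is a covariant relative of the improved Hardy inequality for divergence-free fields of Costin and Maz'ya \cite{CM}. The separate treatment of the radial component there is suggested by \cite[\S 4]{W}.

\section{Elliptic estimates in the neck}\label{s:elliptic}

In this section time is fixed.

\begin{defn}
A connection has a \emph{neck outside} $\lambda$ if $\int_\rho^{2\rho}|F|^2\,dV\le\epsilon_0^2$ whenever $\lambda\le\rho\le1/2$.
\end{defn}

Assume this holds with $\lambda\le2^{-8}$. For $\lambda\le\rho\le1$, let $f(\rho)$ be the $L^2$ norm of $F$ on
$$\{\max(\lambda,\rho/4)<r<\min(1,4\rho)\},$$
so that $f\le2\epsilon_0$.

In integrals against $d\bar V$, norms and derivatives refer to the cylindrical metric, and we write $|X|_1^2=|X|^2+|\nabla X|^2$. By (\ref{normal}), passing between $\bar g$ and $g_0$ changes a quadratic expression in $X$ and $\nabla X$ by at most $C\epsilon_0r^2|X|_1^2$. Covariant operators on the round spheres $\{s\}\times S^3$ carry the subscript $\theta$.

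A \emph{cell} is an annulus whose radii have ratio between $2$ and $4$. For $X$ supported in the neck, the H\"older and Sobolev inequalities on cells give
\begin{equation}\label{sob}
\int|F||X|^2\,d\bar V\le C\int f\,|X|_1^2\,d\bar V .
\end{equation}

The next lemma is the classical Bochner-Yano argument.

\begin{lemma}\label{sphere}
For an adjoint-valued $1$-form $\omega$ on the round $S^3$, and $|a|\le2$,
$$\int_{S^3}|d_\theta\omega|^2+2|d_\theta^*\omega|^2-a^2|\omega|^2\ \ge\ \frac{4-a^2}4\int_{S^3}\left(|\omega|^2+|\nabla_\theta\omega|^2\right)-C\int_{S^3}|F||\omega|^2 .$$
\end{lemma}

\begin{proof}
Up to the curvature term, the Weitzenb\"ock formula reads
$$\|d_\theta\omega\|^2+\|d_\theta^*\omega\|^2=\|\nabla_\theta\omega\|^2+2\|\omega\|^2.$$
Since $|\nabla_\theta\omega|^2\ge\frac12|d_\theta\omega|^2$, this implies $\|d_\theta\omega\|^2+2\|d_\theta^*\omega\|^2\ge4\|\omega\|^2$. Add the two relations with weights $1-a^2/4$ and $a^2/4$.
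\end{proof}

\begin{prop}\label{agmon}
There is a constant $C_0$, independent of $\epsilon_0$, with the following property. Let $\lambda\le r_1$ and $16r_1\le r_2\le1$. Suppose that on $[r_1,r_2]$ the radial functions $w>0$ and $\beta$ satisfy
$$|\partial_s\log w|\le2-\beta,\qquad C_0(f+\epsilon_0r^2)\le\beta\le1,$$
with $w$ Lipschitz. Then
\begin{multline*}
\int_{r_1}^{r_2}\beta w^2|F|^2\,dV+\int_{2r_1}^{r_2/2}\beta w^2|F|_1^2\,d\bar V\\
\le C\left(\sum_{i=1,2}w(r_i)^2f(r_i)^2+\int_{r_1}^{r_2}\frac{w^2}{\beta}\,r^2|U|^2\,dV\right).
\end{multline*}
\end{prop}

\begin{proof}
Let $\chi(s)$ be a cutoff supported in $r_1<r<r_2$ and equal to $1$ for $2r_1\le r\le r_2/2$, with $|\chi'|\le C$. Put $a=\partial_s\log w$ and $X=\chi wF=ds\wedge\Phi+\Omega$. Let $\bar D^*$ be the adjoint for $\bar g$. Since $DF=0$ and $\bar D^*F=r^2U$, we have the pointwise identity
\begin{equation}\label{ims}
|DX|^2+|\bar D^*X|^2-|(\chi w)'|^2|F|^2=\LA r^2U,\bar D^*(\chi wX)\RA
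\end{equation}
in the metric $\bar g$. The right side is at most $Cw|r^2U||X|_1$. Also $|(\chi w)'|^2\le a^2\chi^2w^2+C|\chi'|w^2$.

Now pass to $g_0$. The cross terms in $|DX|^2+|D^*X|^2$ are $-2\LA\nabla_s\Omega,d_\theta\Phi\RA$ and $-2\LA\nabla_s\Phi,d_\theta^*\Omega\RA$. Their integrals cancel, up to a commutator bounded by $C\int|F||X|^2$. The remaining terms are
$$|\nabla_sX|^2+|d_\theta\Phi|^2+|d_\theta^*\Phi|^2+|d_\theta\Omega|^2+|d_\theta^*\Omega|^2 .$$
The Bianchi identity gives $d_\theta\Omega=0$. The $ds$ component of $\bar D^*X$ is that of $\chi wr^2U$, so
$$|d_\theta^*\Phi|\le Cw|r^2U|+C\epsilon_0r^2|X|_1.$$
Apply Lemma \ref{sphere} to $\Phi$ and to $*_{S^3}\Omega$, noting that $4-a^2\ge2\beta$. With (\ref{sob}) and (\ref{ims}), this yields
$$\int\beta|X|_1^2\,d\bar V\le C\int\Big((f+\epsilon_0r^2)|X|_1^2+w|r^2U||X|_1+w^2|r^2U|^2+|\chi'|w^2|F|^2\Big)d\bar V .$$
For $C_0$ large the first term is absorbed, and Young's inequality handles the second. Finally, $|r^2U|_{\bar g}^2\,d\bar V=r^2|U|_g^2\,dV$, and the two end annuli contribute at most $C\sum w(r_i)^2f(r_i)^2$.
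\end{proof}

\begin{cor}\label{rough}
If $\epsilon_0$ is small, the following hold.

\noindent$(a)$ For $\lambda\le\rho\le1$,
$$f(\rho)^2\le C\epsilon_0^2\left(\frac{\lambda^3}{\rho^3}+\rho^3\right)+C\int_{4\lambda}^{1/4}\min\left(\frac r\rho,\frac\rho r\right)^3r^2|U|^2\,dV .$$

\noindent$(b)$ On any cell in $\{2\lambda\le r\le1/2\}$ which meets $\{r=\rho\}$,
$$\|F\|_{L^4(d\bar V)}\le C\left(\epsilon_0\lambda/\rho+\epsilon_0\rho+\rho u\right).$$

\noindent$(c)$ For $\lambda\le\rho\le1/8$,
$$\int_{B_{2\rho}}r^2|F|^2\,dV\le C\left(E\lambda^2+\rho^5+\int_{B_{1/4}}\min(r,\rho)^4|U|^2\,dV\right).$$
\end{cor}

\begin{proof}
Apply Proposition \ref{agmon} with $\beta=1/2$. For ($a$), take $w^2=\min(r/\rho,\rho/r)^3$ on $[4\lambda,1/4]$; the claim is trivial unless $16\lambda\le\rho\le1/16$. For ($b$), take the same weight on $[\lambda,1]$ and use the Sobolev inequality. For ($c$), take $w^2=\min(r^2,\rho^5/r^3)$ on $[\lambda,1/4]$.
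\end{proof}

\section{Decay estimates}\label{s:decay}

\subsection{A Hardy inequality for co-closed forms}
Fix $\gamma=10^{-3}$. For an adjoint-valued $1$-form $Z=z\,ds+\zeta$ on the cylinder, write $\hat Z=Z+\gamma^{-1}z\,ds$.

\begin{lemma}\label{leray}
Let $Z$ be Lipschitz with compact support, and let $-\gamma\le a(s)\le2$ be measurable. Put $b=2-a$ and $e=d_\theta^*\zeta-\nabla_sz-bz$. Then, in the metric $g_0$,
\begin{multline*}
\int\LA DZ-a\,ds\wedge Z,\ D\hat Z+a\,ds\wedge Z\RA\,d\bar V\\
\ge c\int b|Z|_1^2\,d\bar V-C\int\left(|F||Z|^2+|e||Z|_1\right)d\bar V .
\end{multline*}
\end{lemma}

\begin{proof}
All integral relations below hold up to a multiple of the last integral. Since $|e|\le C|Z|_1$, we may then compute as if $e=0$. The integrand on the left equals
$$|\nabla_s\zeta-d_\theta z|^2+|d_\theta\zeta|^2-a^2|\zeta|^2+\gamma^{-1}\left(|d_\theta z|^2-\LA\nabla_s\zeta-a\zeta,d_\theta z\RA\right).$$
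Integration by parts gives
\begin{align*}
-\int\LA\nabla_s\zeta-a\zeta,d_\theta z\RA=\int\LA d_\theta^*\zeta,\nabla_sz+az\RA&=\int\LA\nabla_sz+bz,\nabla_sz+az\RA\\
&=\int|\nabla_sz|^2+ab|z|^2,
\end{align*}
because $a+b$ is constant. Since $4-a^2\ge b$, Lemma \ref{sphere} gives
$$\int|d_\theta\zeta|^2-a^2|\zeta|^2\ge\int\frac b4\left(|\zeta|^2+|\nabla_\theta\zeta|^2\right)-4|\nabla_sz|^2-4b^2|z|^2 .$$
Next, pair the relation $bz=d_\theta^*\zeta-\nabla_sz$ with $bz$ and integrate over each sphere. We find $\int b^2|z|^2\le\int2b|\zeta||d_\theta z|+|\nabla_sz|^2$. As $b\le3$, this implies
$$6\int b^2|z|^2\le\int\frac b8|\zeta|^2+864|\nabla z|^2 .$$
Altogether, the left side of the Lemma is at least
$$\int|\nabla_s\zeta-d_\theta z|^2+\frac b8\left(|\zeta|^2+|\nabla_\theta\zeta|^2\right)+132|\nabla z|^2+b\,(2b+1000a)|z|^2 .$$
Since $2b+1000a=4+998a\ge3$, the result follows.
\end{proof}

\subsection{Decay of $D^*F$}
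For the rest of the section, suppose that $A(t)$ has a neck outside $\lambda\le2^{-8}$ for $0\le t\le\sigma$, where $\sigma\le1$. Put
\begin{gather*}
L=|\log\lambda|,\qquad\alpha=L\int_0^\sigma u^2\,dt,\qquad q(t)=\lambda^2\min(\sqrt t,\,Lt),\\
\nu(r,t)=\frac1L+\min\left(1,\frac{r^2}t\right)^\gamma,\qquad m(r,t)=\min\left(r^4,\frac q\nu\right),\qquad\mathcal D(t)=\int_{B_1}\frac m{r^2}|U|^2\,dV .
\end{gather*}
Note that $\lambda^2t\le q\le\lambda^2$ and $1/L\le\nu\le2$.

\begin{thm}\label{decay}
If $\epsilon_0$ is small and $\alpha\le1$, then
$$\sup_{0<t\le\sigma}\int_{4\lambda}^{1/4}m|U|^2\,dV+\int_0^\sigma\mathcal D\,dt\le C_E\,\alpha\lambda^2 .$$
\end{thm}

\begin{proof}
On $2\lambda\le r\le1/2$, define
$$w_1=\sqrt L\,r^{2-1/L}e^{\lambda/r-r},\qquad w_2=\sqrt{q/\nu},\qquad\frac1w=\frac1{w_1}+\frac1{w_2}.$$
Then $w_1$ is comparable to $\sqrt L\,r^2$. Let $a=\partial_s\log w$ and $b=2-a$, and define $b_1,b_2$ likewise from $w_1,w_2$. We have
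$$b=\frac w{w_1}b_1+\frac w{w_2}b_2,\qquad b_1=\frac\lambda r+r+\frac1L\le2\le b_2\le2+\gamma .$$
Hence $b_1\le b\le2+\gamma$ and $b\ge2w/w_2$. Together with $w_2^2\le L\lambda^2$ and $|\partial_t\log w_2|\le1/t$, this gives
\begin{equation}\label{weights}
w^2\le bL\lambda^2,\qquad\partial_t(w^2)\le bw^2/t,\qquad bw^2\ge cm .
\end{equation}
For the last item, use $b\ge1/L$ where $w_1\le w_2$, and $b\ge1$ elsewhere.

Let $\chi(s)$ be a cutoff supported in $2\lambda<r<1/2$ and equal to $1$ for $4\lambda\le r\le1/4$, with $|\chi'|\le C$. Put $Z=\chi wU$ and $Y=\chi w\hat Z$, and let
$$Q=\int\LA U,Y\RA\,dV=\int\chi^2w^2\left(|U|^2+\gamma^{-1}|U(\partial_r)|^2\right)dV,\qquad\mathcal G=\int b|Z|_1^2\,d\bar V .$$
Observe that $|Z|_{\bar g}^2\,d\bar V=\chi^2w^2r^{-2}|U|_g^2\,dV$. Also $Q\to0$ as $t\to0$, because $w^2\le Lq$.

Differentiating $U=D^*F$ gives $\partial_tU=D^*D(J-U)+F\#(J-U)$, where $\#$ denotes a bilinear contraction. Therefore
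\begin{multline}\label{Qprime}
\frac12Q'+\int\LA DU,DY\RA\,d\bar V\le C\int\chi^2\frac{bw^2}t|U|^2\,dV\\
+C\int\left(w|DJ||Z|_1+w|F||J||Z|+|F||Z|^2\right)d\bar V .
\end{multline}
Here we used conformal invariance to write two of the integrals in the metric $\bar g$. We estimate the terms in turn.

\emph{The principal term.} We have
\begin{align*}
\chi w\,DU&=DZ-a\,ds\wedge Z-\chi'w\,ds\wedge U,\\
DY&=\chi w\left(D\hat Z+a\,ds\wedge Z+\chi'w\,ds\wedge U\right).
\end{align*}
The identity $D^*U=0$ is equivalent to $\bar D^*(r^2U)=0$, so $\bar D^*Z=bz-\chi'w\,U(\partial_s)$. Thus Lemma \ref{leray} applies with $|e|\le C(\epsilon_0r^2|Z|_1+|\chi'wU|)$. On the support of $\chi'$ we have $b\ge1/4$ and $w^2r^{-2}\le CL\lambda^2$, and everywhere $b\ge r^2$. Young's inequality now gives
$$\int\LA DU,DY\RA\,d\bar V\ge(c-C\epsilon_0)\,\mathcal G-CL\lambda^2u^2-C\int|F||Z|^2\,d\bar V .$$

\emph{The curvature term.} On a cell at radius $\rho$, Corollary \ref{rough}$b$ gives
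\begin{align*}
\int|F||Z|^2\,d\bar V&\le C\left(\epsilon_0\lambda/\rho+\epsilon_0\rho+\rho u\right)\|Z\|_{H^1}\|Z\|_{L^2}\\
&\le C\epsilon_0\left(\frac\lambda\rho+\rho+\frac1L\right)\|Z\|_{H^1}^2+\frac{CL}{\epsilon_0}u^2\rho^2\|Z\|_{L^2}^2 .
\end{align*}
Since $b\ge b_1$, the sum over cells is at most $C\epsilon_0\mathcal G+C_ELu^2Q$.

\emph{The force.} By (\ref{weights}) and the Sobolev inequality, both $\|w|Z|_1\|_{L^2}$ and $\|wZ\|_{L^4}$ are at most $C\lambda\sqrt{L\mathcal G}$. The norms $\|DJ\|_{L^2}$, $\|F\|_{L^2}$, and $\|J\|_{L^4}$ are conformally invariant. So the terms containing $J$ contribute at most $C_E\,u\lambda\sqrt{L\mathcal G}$.

\emph{The time derivative of the weight.} Let $c'$ be a small constant. The region $r^2\le c't$ contributes at most $Cc'\mathcal G$ to the first integral on the right of (\ref{Qprime}). Outside this region $\nu\ge(c')^\gamma$, so $w^2/t\le Cq/t\le CL\lambda^2$, and the contribution is at most $CL\lambda^2u^2$.

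For $c'$ and $\epsilon_0$ small, we conclude that
$$Q'+c\,\mathcal G\le C_ELu^2\,(Q+\lambda^2).$$
Gronwall's inequality gives $\sup Q+\int_0^\sigma\mathcal G\,dt\le C_E\alpha\lambda^2$. By the last item of (\ref{weights}), this proves the Theorem, except for the parts $r\le4\lambda$ and $r\ge1/4$ of $\mathcal D$. On those parts, $m/r^2\le16L\lambda^2$.
\end{proof}

\subsection{Flux through a moving annulus}
For $K\ge16$, set
\begin{gather*}
\rho(t)=(Kq(t))^{1/4},\qquad t_*=K^2L\lambda^2,\\
\mathcal F(t)=\int_\rho^{2\rho}|F|^2\,dV+\frac1{L\rho^4}\int_\lambda^{2\rho}r^4|F|^2\,dV .
\end{gather*}
For $t_*\le t\le\sigma$ we have $K\lambda^2t\le\rho^4\le t^2/K$, and hence $2\lambda\le\rho\le\sqrt t/2$.

\begin{prop}\label{flux}
Let $\epsilon_0$ be small. If $t_*\le\sigma$ and $\alpha$ is small depending on $E$, then
$$\int_{t_*}^\sigma\mathcal F\,dt\le C_E\lambda^2\left(K^{-1}+K\sqrt\sigma+K\alpha\right).$$
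\end{prop}

\begin{proof}
Fix $t\in[t_*,\sigma]$. By Theorem \ref{decay} we may assume $\int_{4\lambda}^{1/4}m|U|^2\,dV\le\epsilon_0^2\lambda^2$. Since $m\ge\frac12\min(r^4,\lambda^2t)$, we have $r^2\le2m\left(r^{-2}+r^2/\lambda^2t\right)$. Corollary \ref{rough}$a$ therefore gives
\begin{equation}\label{fsmall}
f(r)\le C\epsilon_0\left(\frac\lambda r+\frac r{\sqrt t}\right).
\end{equation}
Used directly, the same Corollary gives $f(\sqrt t)^2\le C(\lambda^2/t+t+tu^2)$.

On $\lambda\le r\le\sqrt t$, let
$$\beta=\frac15\left(\frac\lambda r+\min\left(\frac r\rho,\frac\rho r\right)+\nu\right).$$
Then $1/5L\le\beta\le1$ and $\int\beta\,ds\le C$. Since $\nu\ge r/\sqrt t$, (\ref{fsmall}) implies $\beta\ge C_0(f+\epsilon_0r^2)$ for $\epsilon_0$ small. This is the last condition on $\epsilon_0$, which is now fixed.

Define $w$ by $w(\rho)=1$ and $\partial_s\log w=\pm(2-\beta)$, with the plus sign for $r<\rho$ and the minus sign for $r>\rho$. Then $w$ is comparable to $\min(r/\rho,\rho/r)^2$. In particular $w^2\le C\beta$ and $w^2r^4\le C\rho^4$, so
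$$\frac{w^2r^4}\beta\le C\min\left(r^4,\frac{\rho^4}\nu\right)\le CKm .$$
Proposition \ref{agmon} on $[\lambda,\sqrt t]$ now yields
$$\mathcal F\le C\left(\frac{\lambda^4}{Kq}+Kq\left(\frac{\lambda^2}{t^3}+\frac1t+\frac{u^2}t\right)+K\mathcal D\right).$$
Integrate over $[t_*,\sigma]\subset[\lambda^2,1]$, using
\begin{gather*}
\int\frac{\lambda^2}q\,dt\le\int\left(\frac1{\sqrt t}+\frac1{Lt}\right)dt\le4,\qquad\int\frac q{t^3}\,dt\le\frac{L\lambda^2}{t_*}=\frac1{K^2},\\
\int\frac qt\,dt\le2\lambda^2\sqrt\sigma,\qquad\int\frac qt\,u^2\,dt\le\lambda^2\alpha,
\end{gather*}
and Theorem \ref{decay} for the last term.
\end{proof}

\section{Proof of Main Theorem}\label{s:main}

We first show that a bubble cannot shrink both quickly and cheaply.

\begin{prop}\label{step}
Given $E$ and $\eta>0$, there is $c_1>0$ with the following property. Let $0<\mu\le\lambda$ and $\sigma>0$. Suppose that $A(t)$ has a neck outside $\lambda$ for $0\le t\le\sigma$, that $A(\sigma)$ has a neck outside $\mu$, and that
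$$\max\left\{\lambda,\ \ \sigma,\ \ |\log\lambda|\int_0^\sigma u^2\,dt,\ \ \lambda^2u(\sigma)^2\right\}\le c_1 .$$
Then
$$\int_{B_\lambda}r^2|F(0)|^2\,dV\le C_E\,\mu^2+\eta\lambda^2 .$$
\end{prop}

\begin{proof}
We use the notation of \S\ref{s:decay}. We will choose $K$ large, and then $c_1$ small depending on $K$.

Let $\tau=\min(t_*,\sigma)$, so that $\int_0^\tau u\,dt\le K\lambda\sqrt\alpha$. By (\ref{local}) with $\psi=r^2\varphi(r/\lambda)/4\lambda^2$,
\begin{equation}\label{start}
\int_{B_\lambda}r^2|F(0)|^2\,dV\le\int_{B_{2\lambda}}r^2|F(\tau)|^2\,dV+C_EK\sqrt\alpha\,\lambda^2 .
\end{equation}

At the final time, let $\rho_1=\max(\lambda,\rho(\sigma))\le K^{1/4}\sqrt\lambda$. Then $\min(r,\rho_1)^4\le\lambda^4+2Km$. Apply Corollary \ref{rough}$c$ to the neck outside $\mu$. Using Theorem \ref{decay} for $r\ge4\lambda$, and $r^4\le C\lambda^4$ for $r\le4\lambda$, we obtain
\begin{equation}\label{finish}
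\int_{B_{2\rho_1}}r^2|F(\sigma)|^2\,dV\le C_E\left(\mu^2+K^{5/4}\lambda^{5/2}+\lambda^4u(\sigma)^2+K\alpha\lambda^2\right).
\end{equation}
If $\sigma\le t_*$, these two estimates suffice.

Otherwise, apply Lemma \ref{moment} on $[t_*,\sigma]$. On $B_{2\rho}$ we have $r^4\le32Km$. Moreover $\rho^4\le K\lambda^2$, so
$$u\|r^2F\|_{L^2(B_{2\rho})}\le u\sqrt E\lambda^2+u\sqrt{L\rho^4\mathcal F}\le u\sqrt E\lambda^2+\mathcal F+KL\lambda^2u^2 .$$
It follows that
$$-I'\le CI+C_E\left(\mathcal F+K\mathcal D+KL\lambda^2u^2+\lambda^2u\right).$$
By Gronwall's inequality, Theorem \ref{decay}, and Proposition \ref{flux},
$$I(t_*)\le CI(\sigma)+C_E\lambda^2\left(K^{-1}+K\sqrt\sigma+K\sqrt\alpha\right).$$
Since $\rho(t_*)\ge2\lambda$, the integral on the right of (\ref{start}) is at most $I(t_*)$, while $I(\sigma)$ is bounded by (\ref{finish}). Choosing $K$ and then $c_1$ completes the proof.
\end{proof}

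Next we show that little energy can flow inward through a neck, even over a long time.

\begin{lemma}\label{leak}
Let $K\ge4$, and suppose that $A(t)$ has a neck outside $\lambda$ for $t_1\le t\le t_2$. If $\int_{t_1}^{t_2}u^2\,dt\le1$ and $K^2\sqrt\lambda\,(1+t_2-t_1)\le1$, then
$$\En(\lambda,t_2)\le\En(K^2\lambda,t_1)+C/\log K .$$
\end{lemma}

\begin{proof}
Let $\ell(t)^2=\min\left(K^2\lambda^2+(t-t_1)/K^2,\ \lambda\right)$. Let $\psi$ equal $1$ for $r\le\ell$, vanish for $r\ge K\ell$, and be linear in $\log r$ in between. In the intermediate region,
$$|\nabla\psi|=\frac1{r\log K},\qquad\partial_t\psi\le\frac1{r^2\log K}.$$
Summing Corollary \ref{rough}$a$ over dyadic radii gives
$$\int_\ell^{K\ell}r^{-2}|F|^2\,dV\le C\left(\lambda^3\ell^{-5}+K\ell+u^2\right).$$
By (\ref{hardy}), we also have $\int\psi\LA J-U,U\RA\le\int\psi|J|^2\le CK^2\lambda u^2\le CK^{-2}u^2$. Hence (\ref{energy}) implies
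$$\frac d{dt}\int\psi|F|^2\,dV\le\frac C{\log K}\left(\lambda^3\ell^{-5}+K\sqrt\lambda+u^2\right).$$
Since $\int_{t_1}^{t_2}\lambda^3\ell^{-5}dt\le K^{-1}+(t_2-t_1)\sqrt\lambda$, the expression in parentheses has bounded time integral.
\end{proof}

\begin{thm}\label{technical}
Given $E,K_0\ge1$ and $\eta>0$, there is a constant $C_1$ with the following property. Let $A(t)$, $0\le t\le T$, be a smooth path of connections on a normalized ball, with $\En(1,t)\le E$ and $\int_0^Tu^2\,dt\le1$. Let $\kappa>0$, and assume that for all $\lambda$ and $t$,
\begin{equation}\label{H}
\En(\lambda,t)\ge\kappa\quad\Longrightarrow\quad A(t)\text{ has a neck outside }K_0\lambda .
\end{equation}
If $\En(r_0,0)<\kappa$ for some $0<r_0\le1$, then
$$\En\left(r_0^{C_1}e^{-C_1(1+T)},\,T\right)<\kappa+\eta .$$
\end{thm}

\begin{proof}
Constants in this proof may depend on $E,K_0,\eta$. Fix $K$ so that the error in Lemma \ref{leak} is at most $\eta/2$, and put $K_1=K^2K_0$. We will choose $\vartheta\le1/2K_1$ small, and then $c_2$ small depending on $\vartheta$.

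Let $\lambda_i=\vartheta^i$, and let $i_0\ge1$ be the least integer with $\lambda_{i_0}\le c_2r_0e^{-2T}$. Then
\begin{equation}\label{i0}
T\le Ci_0,\qquad i_0\le C\left(1+T+|\log r_0|\right).
\end{equation}
Suppose that $\En(\lambda_n,T)\ge\kappa+\eta$ for some $n>i_0$. It suffices to show that $n\le Ci_0$.

For $i_0\le i\le n$, let $t_i$ be the last time at which $\En(\lambda_i,t)=\kappa$. These times exist, and $t_i\le t_{i+1}$. By (\ref{H}), there is a neck outside $K_0\lambda_i$ throughout $[t_i,T]$. Lemma \ref{leak} applies by the choice of $i_0$, and gives
\begin{equation}\label{excess}
\En(K_1\lambda_i,t_i)\ge\kappa+\eta/2 .
\end{equation}
Since $\En(\lambda_i,t_i)=\kappa$, it follows that
\begin{equation}\label{lower}
\int_{B_{K_1\lambda_i}}r^2|F(t_i)|^2\,dV\ge\frac\eta2\lambda_i^2 .
\end{equation}

We claim that for $i_0\le i<n$,
\begin{equation}\label{dichotomy}
t_{i+1}-t_i\ge c_2\qquad\text{or}\qquad\int_{t_i}^{t_{i+1}}u^2\,dt\ge\frac{c_2}i .
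\end{equation}
Suppose that both fail. For $t\in[t_i,t_{i+1}]$ with $t_{i+1}-t\le\lambda_i^2$, (\ref{local}) and (\ref{excess}) for the index $i+1$ give
\begin{equation}\label{window}
\En(2K_1\lambda_{i+1},t)\ge\kappa+\eta/2-C_E\sqrt{c_2}/\vartheta>\kappa .
\end{equation}
As $2K_1\lambda_{i+1}\le\lambda_i$, this cannot hold at $t=t_i$. Hence $t_{i+1}-t_i>\lambda_i^2$, and we can choose $t'\in[t_{i+1}-\lambda_i^2,t_{i+1}]$ with $\lambda_i^2u(t')^2\le c_2$. By (\ref{window}) and (\ref{H}), $A(t')$ has a neck outside $\mu=2K_0K_1\lambda_{i+1}$.

Now apply Proposition \ref{step} on $[t_i,t']$, with $\lambda=K_1\lambda_i$ and with $\eta/8K_1^2$ in place of $\eta$. Its hypotheses hold for $c_2$ small, because $|\log\lambda|\le i|\log\vartheta|$. Comparing with (\ref{lower}), we obtain
$$\frac\eta2\le C_E(2K_0K_1\vartheta)^2+\frac\eta8 .$$
This is false for $\vartheta$ small, which proves (\ref{dichotomy}).

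The first alternative in (\ref{dichotomy}) holds for at most $T/c_2$ indices. By (\ref{i0}),
$$\log\frac n{i_0}\le\sum_{i=i_0}^{n-1}\frac1i\le\frac T{c_2i_0}+\frac1{c_2}\int_0^Tu^2\,dt\le C,$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\psi$ in (\ref{energy}) to be the square of a cutoff. Young's inequality and (\ref{hyp}) show that $\int_0^T\!\int|U|^2$ is finite on a neighborhood of $x$.

Suppose that the limit in the statement is $E_0>0$. Put $\eta=\frac13\min(E_0,\epsilon_0^2)$ and $\kappa=E_0-2\eta$. Rescale a small ball about $x$ to a normalized one, and discard an initial interval of time, so that
$$\En(1,t)\le E_0+\eta\quad(0\le t<T),\qquad\int_0^Tu^2\,dt\le1 .$$
If $\En(\lambda,t)\ge\kappa$, then the energy outside $B_\lambda$ is at most $3\eta\le\epsilon_0^2$. So (\ref{H}) holds with $K_0=1$. Since $A(0)$ is smooth, $\En(r_0,0)<\kappa$ for some $r_0$.

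Apply Theorem \ref{technical} on $[0,t]$ for each $t<T$. We obtain a single radius $\lambda>0$ with $\En(\lambda,t)<E_0-\eta$ for all $t<T$. This contradicts the definition of $E_0$.
\end{proof}

\section{Growth of the curvature}\label{s:growth}

In this section $M$ is closed, $J=0$, and $|F(0)|\le\Lambda$. Constants may depend on $M,G,\Lambda$, and the energy levels in each statement. Both $\|F(t)\|_{L^2(M)}$ and $\int\|U\|_{L^2(M)}^2dt$ are bounded by such a constant. Let
$$\En^*(\rho,t)=\max_{x\in M}\int_{B_\rho(x)}|F(t)|^2\,dV.$$

We use the standard $\epsilon$-regularity theorem, in the form \cite[Proposition 3.1]{W}: there are $\epsilon_1,R_M>0$ such that if $\rho\le R_M$ and $\En^*(\rho,\cdot)\le\epsilon_1$ on $[t-\rho^2,t]$, then $|F(t)|\le C\rho^{-2}$. We take $R_M\le1$ so small that all balls of radius at most $R_M$ rescale to normalized balls.

The following lemma is a standard consequence of bubbling analysis.

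\begin{lemma}\label{threshold}
Given $\kappa<\hbar$ and $\epsilon>0$, there is $K\ge8$ such that the following hold for any connection and any center, provided that $K\rho\le1$ and $K\rho\|D^*F\|_{L^2(M)}\le1$.

\noindent$(a)$ If $B_{K\rho}$ has energy at most $\kappa$, then $B_{4\rho}$ has energy at most $\epsilon$.

\noindent$(b)$ If $B_{K\rho}\setminus B_{\rho/K}$ has energy at most $\kappa$, then $B_{4\rho}\setminus B_{\rho/4}$ has energy at most $\epsilon$.
\end{lemma}

\begin{proof}
Take counterexamples with $K\to\infty$, and rescale so that $\rho=1$. We obtain connections $A_i$ on domains exhausting $\mathcal U=\R^4$ or $\R^4\setminus\{0\}$. They have energy at most $\kappa$ and $\|D^*F_{A_i}\|_{L^2}\to0$, and the metrics tend to the flat one.

Consider a ball on which the energies are at most a small constant $\epsilon_2$. Uhlenbeck's Coulomb gauge \cite{Ugauge} and interior elliptic estimates bound the $A_i$ in $H^2$ on smaller balls. So a subsequence converges there, strongly in $H^1$, to a smooth Yang-Mills connection.

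For $\mathcal U'\Subset\mathcal U$ and $y\in\mathcal U'$, let $\varrho_i(y)\le d(y,\partial\mathcal U')$ be the largest radius for which the ball about $y$ has energy at most $\epsilon_2$. Suppose first that for each $\mathcal U'$, the ratios $\varrho_i(y)/d(y,\partial\mathcal U')$ are bounded below. Then the local limits patch to a Yang-Mills connection on $\mathcal U$, with energy in $[\epsilon,\kappa]$.

Otherwise, for some $\mathcal U'$ the minimum ratio tends to zero along a subsequence. Rescale by $\varrho_i(y_i)$ about a minimizing point $y_i$. The unit ball then has energy $\epsilon_2$, and in any compact set the balls of radius $1/2$ eventually have energy at most $\epsilon_2$. The limit is a Yang-Mills connection on $\R^4$, with energy in $[\epsilon_2,\kappa]$.

In both cases the limit extends to $S^4$ by removal of singularities \cite{Urem}. This contradicts $\kappa<\hbar$.
\end{proof}

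\begin{prop}\label{descent}
Let $0<\kappa_2<\kappa_1<\kappa_2+\hbar$ and $R\le R_M$. If $\En^*(R,t)\le\kappa_1$ on $[0,T]$, then
$$\En^*\left(e^{-C(1+T)/R^2},\,t\right)\le\kappa_2\qquad(0\le t\le T).$$
\end{prop}

\begin{proof}
Choose $0<\kappa_*<\kappa_2$ and $\kappa'$ with $\kappa_1-\kappa_*<\kappa'<\hbar$. Let $K$ be given by Lemma \ref{threshold} for $\kappa'$ and $\epsilon_0^2/2$. Let $\delta>0$ be small, depending on these choices. Consider an interval $[t_1,t_2]\subset[0,T]$ with $\int_{t_1}^{t_2}\|U\|_{L^2}^2\,dt\le\delta^2$, and put
$$R_1=\min\left(R/2K,\ \sqrt{t_2-t_1}\right).$$

Suppose that $B_\lambda(x)$ has energy at least $\kappa_*$ at a time $t\in[t_1,t_2]$, and let $2K\lambda\le\rho\le R_1$. Then $B_{2K\rho}\setminus B_{\rho/2K}$ has energy at most $\kappa_1-\kappa_*$ at time $t$. Choose $t'\in[t_1,t_2]$ with $|t'-t|\le\rho^2$ and $\rho\|U(t')\|_{L^2}\le\delta$. By (\ref{local}), the hypotheses of Lemma \ref{threshold}$b$ hold at time $t'$. Its conclusion, and (\ref{local}) again, show that $B_{2\rho}\setminus B_\rho$ has energy at most $\epsilon_0^2$ at time $t$. Thus, after rescaling $B_{R_1}(x)$, (\ref{H}) holds with $K_0=2K$ for every $\kappa\ge\kappa_*$.

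Fix $\eta>0$. We deduce that for $\kappa\ge\kappa_*$ and $r_0\le R_M$,
\begin{equation}\label{pass}
\En^*(r_0,t_1)<\kappa\quad\Longrightarrow\quad\En^*\left(r_0^{C}e^{-C(1+T)/R^2},\,t_2\right)<\kappa+\eta,
\end{equation}
where $C$ also depends on $\eta$. Indeed, if $t_2-t_1\le cr_0^2$ for a small $c$, this follows from the one-sided form of (\ref{local}). Otherwise $R_1\ge c'\min(R,r_0)$ for some $c'>0$, and the rescaled interval has length at most $1+4K^2T/R^2$. Then (\ref{pass}) follows from Theorem \ref{technical}, with initial radius $\min(1,r_0/R_1)$.

Any interval $[0,t]$ can be divided into $n$ intervals as above, where $n$ depends only on $\delta$ and the energy bound. Put $\eta=(\kappa_2-\kappa_*)/n$. Choose $r_0$, depending on $\Lambda$, so that $\En^*(r_0,0)<\kappa_*$. Applying (\ref{pass}) $n$ times gives the result.
\end{proof}

\begin{lemma}\label{last}
Let $R\le R_M$. If $\En^*(R,t)\le\kappa<\hbar$ on $[0,T]$, then $|F|\le CR^{-2}$ on $M\times[0,T]$.
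\end{lemma}

\begin{proof}
The maximum principle bounds $|F|$ up to a time $t_0(M,G,\Lambda)>0$. After decreasing $R$ by a bounded factor, we need only consider times $t\ge t_0\ge R^2$.

Let $K$ be given by Lemma \ref{threshold} for $\kappa$ and $\epsilon_1/2$, and let $\delta\le1/K$ be small. Hardy's inequality in time gives
$$\int_0^t\left(\frac1\tau\int_{t-\tau}^t\|U\|_{L^2}\right)^2d\tau\le4\int_0^t\|U\|_{L^2}^2\le C .$$
Since $\int d\tau/\tau$ diverges at zero, there is $\rho\in[cR,R/K]$ with $\int_{t-2\rho^2}^t\|U\|_{L^2}\le\delta\rho$. Choose $t'\in[t-2\rho^2,t-\rho^2]$ with $\rho\|U(t')\|_{L^2}\le\delta$. Lemma \ref{threshold}$a$ gives $\En^*(4\rho,t')\le\epsilon_1/2$. The one-sided form of (\ref{local}) then gives $\En^*(\rho,\cdot)\le\epsilon_1$ on $[t',t]$, and $\epsilon$-regularity applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tower}]
We may assume $\Theta>0$ and $R\le R_M$. Fix $T$, and let $\kappa_j=\Theta\left(1-\frac j{N+1}\right)$ for $0\le j\le N$. Consecutive levels differ by less than $\hbar$, and $\kappa_N<\hbar$.

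Starting from $R_0=R$, Proposition \ref{descent} gives radii $R_j\le R_M$ with $\En^*(R_j,\cdot)\le\kappa_j$ on $[0,T]$ and
$$R_{j+1}^{-2}\le\exp\left(C(1+T)R_j^{-2}\right).$$
By induction, enlarging $C$ at each step, $R_j^{-2}\le\exp_j(C(1+T))$ for $1\le j\le N$. Now apply Lemma \ref{last} with radius $R_N$.
\end{proof}

\section{Yang-Mills-Higgs flow}\label{s:ymh}

\begin{proof}[Proof of Corollary \ref{ymh}]
Short-time existence for smooth data follows from De Turck's trick, as in \cite[\S 6.3]{DK} and \cite{FH}. It therefore suffices to show that a smooth solution on $[0,T)$, with $T<\infty$, converges smoothly as $t\to T$. Constants may depend on the solution and on $T$.

We first verify (\ref{hyp}). By the assumption on $W$ and the maximum principle, $\phi$ is bounded. The energy identity then bounds $\|F\|_{L^2}$ and $\|\nabla\phi\|_{L^2}$. It also shows that $\partial_t\phi$, and hence $\nabla^*\nabla\phi$, belongs to $L^2(M\times[0,T))$.

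Integration by parts gives $\int|\nabla\phi|^4\le C\int|\phi||\nabla\phi|^2|\nabla^2\phi|$, so
\begin{equation}\label{gn}
\|\nabla\phi\|_{L^4}^2\le C\|\nabla^2\phi\|_{L^2}.
\end{equation}
Since $D(\nabla\phi)=F\cdot\phi$, the Weitzenb\"ock formula for $\nabla\phi$ gives
\begin{align*}
\|\nabla^2\phi\|_{L^2}^2&\le\|\nabla^*\nabla\phi\|_{L^2}^2+\|F\cdot\phi\|_{L^2}^2+C\int(1+|F|)|\nabla\phi|^2\,dV\\
&\le\|\nabla^*\nabla\phi\|_{L^2}^2+C+C\|\nabla^2\phi\|_{L^2}.
\end{align*}
Thus $\nabla^2\phi\in L^2(M\times[0,T))$. We have $|J_\phi|\le C|\nabla\phi|$ and $|\nabla J_\phi|\le C(|\nabla\phi|^2+|\nabla^2\phi|)$, so (\ref{hyp}) follows from (\ref{gn}).

By Theorem \ref{main} and compactness, $\int|F(t)|^2$ is uniformly small on small balls, for $t<T$. A partition of unity and the Sobolev inequality then give, for each $\epsilon>0$ and every function $h$,
\begin{equation}\label{formbound}
\int|F|h^2\,dV\le\epsilon\|\nabla h\|_{L^2}^2+C_\epsilon\|h\|_{L^2}^2 .
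\end{equation}

The pair $\Psi=(F,\nabla\phi)$ satisfies a system
\begin{equation}\label{system}
(\partial_t+\nabla^*\nabla)\Psi=\Psi\#\Psi+\mathcal B(x,\phi)\Psi,
\end{equation}
with $\mathcal B$ smooth and equivariant. For $F$, this uses $DJ_\phi=\nabla\phi\#\nabla\phi+\phi\#\phi\#F$. For $\nabla\phi$, the term $(D^*F)\cdot\phi$ from commuting derivatives cancels the one in $(\partial_tA)\cdot\phi$.

Hence $v=(1+|\Psi|^2)^{1/2}$ satisfies $(\partial_t+\nabla^*\nabla)v\le Cv^2$. For $h=v^3$, we obtain
$$\frac d{dt}\|h\|_{L^2}^2+c\|\nabla h\|_{L^2}^2\le C\int\left(1+|F|+|\nabla\phi|\right)h^2\,dV .$$
Use (\ref{formbound}), together with $\int|\nabla\phi|h^2\le C\|\nabla\phi\|_{L^4}\|h\|_{H^1}\|h\|_{L^2}$. This gives
$$\frac d{dt}\|h\|_{L^2}^2\le C\left(1+\|\nabla\phi\|_{L^4}^2\right)\|h\|_{L^2}^2 .$$
By (\ref{gn}) and Gronwall's inequality, $v^2$ is bounded in $L^3$. For $t\le T$, the heat semigroup maps $L^3$ to $L^\infty$ with norm at most $Ct^{-2/3}$, which is integrable. So $v$ is bounded, by Duhamel's formula.

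Finally, suppose that the covariant derivatives of $\Psi$ of order less than $k$ are bounded. Differentiating (\ref{system}) gives
$$|(\partial_t+\nabla^*\nabla)\nabla^k\Psi|\le C_k\left(1+|\nabla^k\Psi|\right),$$
so $\nabla^k\Psi$ is bounded by the maximum principle. By induction, all covariant derivatives of $\partial_tA$ and $\partial_t\phi$ are bounded. Therefore $(A,\phi)$ converges smoothly as $t\to T$.
\end{proof}

\appendix

\section{Two examples}

\begin{prop}\label{ex1}
For each $1\le p<2$, there is a smooth path of $SU(2)$ connections on $B_1\subset\R^4$, for $0\le t<1$, whose energy is bounded and concentrates at the origin as $t\to1$, while $\|J\|_{L^p}+\|\nabla_AJ\|_{L^p}$ stays bounded.
\end{prop}

\begin{proof}
We may assume $p>1$. Take the standard instantons $A=\mathrm{Im}(\bar x\,dx)/(\lambda^2+|x|^2)$, with $\lambda=(1-t)^k$. Then $D^*F=0$, and $J=\partial_tA$ satisfies
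$$|J|+|\nabla_AJ|\le C\lambda|\lambda'|(\lambda+r)^{-4}.$$
The $L^p$ norm of the right side is at most $C_p|\lambda'|\lambda^{4/p-3}=C_pk(1-t)^{k(4/p-2)-1}$. This is bounded for $k$ large.
\end{proof}

\begin{prop}\label{ex2}
There is an $SU(2)$ solution of \textup{(YM)} on $\mathbb{CP}^2$ which satisfies \textup{(\ref{level})} with $N=1$, and for which
$$e^{ct}\le\sup|F(t)|\le e^{Ct}$$
for some $c,C>0$ and all large $t$.
\end{prop}

\begin{proof}
Fix $p\in\mathbb{CP}^2$. Serre's construction \cite[Ch.~I, \S 5]{OSS} gives a holomorphic vector bundle
$$0\to\mathcal O(1)\to\mathcal V\to\mathcal I_p(-1)\to0$$
with trivial determinant and $c_2=0$. The corresponding section $\xi_0$ of $\mathcal V(-1)$ vanishes transversally at $p$. Let $A(0)$ be a compatible $SU(2)$ connection. Give $\mathcal O(1)$ its Fubini-Study connection, for which $i\Lambda_\omega F$ is a constant $\mu>0$.

By Donaldson \cite{Don}, the flow satisfies $\bar\partial_{A(t)}=h\,\bar\partial_{A(0)}h^{-1}$, where $\partial_th=-i\Lambda_\omega F_A\,h$ and $h(0)=1$. In particular $\det h=1$. The section $\xi=h\xi_0$ is holomorphic at each time, so $\nabla^*\nabla\xi=(i\Lambda_\omega F_A-\mu)\xi$. Hence
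$$(\partial_t+\nabla^*\nabla)\xi=-\mu\xi,$$
and the maximum principle gives $|\xi|\le Ce^{-\mu t}$.

On the other hand, $\nabla\xi(p)=h(p)\nabla\xi_0(p)$ has constant nonzero determinant, so $|\nabla\xi(p)|\ge c$. Choose a Coulomb gauge on the ball of radius $c(1+\sup|F|)^{-1/2}$ about $p$. The interior estimate for $\bar\partial_A\xi=0$ gives
$$c\le|\nabla\xi(p)|\le C\left(1+\sup|F(t)|\right)^{1/2}e^{-\mu t},$$
which is the lower bound.

For the upper bound we use the theorem of Daskalopoulos and Wentworth \cite{DW}. Any sequence $t_i\to\infty$ has a subsequence along which $A(t_i)$ converges, in the sense of Uhlenbeck, to the Yang-Mills connection on the double dual of the graded Harder-Narasimhan-Seshadri sheaf of $\mathcal V$. Moreover, $\Lambda_\omega F$ converges in $L^2$.

Here the limiting bundle is $\mathcal O(1)\oplus\mathcal O(-1)$, which has $c_2=-1$. In the trace norm, $\|F\|^2_{L^2}=\|\Lambda_\omega F\|^2_{L^2}+8\pi^2c_2$, so exactly $8\pi^2$ of energy is lost in the limit. A Yang-Mills $SU(2)$ connection on $S^4$ which is not an instanton has at least twice the energy of the basic instanton \cite[Corollary 1.2]{GKS}. Thus $\hbar=8\pi^2$.

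It follows that no weak limit of the measures $|F(t)|^2dV$ has an atom of mass greater than $\hbar$. By compactness, (\ref{level}) holds with $\Theta=3\hbar/2$ and some $R>0$. Theorem \ref{tower} gives the upper bound.
\end{proof}

\end{document}
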